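\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fp}{\mathfrak p}
\newcommand{\hj}{\hat\jmath}
\newcommand{\tn}[1]{[\![#1]\!]}
\newcommand{\ip}[1]{\langle\!\langle#1\rangle\!\rangle}

\begin{document}

\title[A universal KPZ lower bound]{A universal KPZ lower bound for coupled KPZ equations, interacting diffusions and anharmonic chains}
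\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nonlinear fluctuating hydrodynamics predicts that every self-coupled conserved mode in one dimension relaxes with dynamical exponent $3/2$. We prove the corresponding lower bound on the mean width of the spectral line, at fixed coupling and for any number of conservation laws. For at least a quarter of the wave numbers in $(0,k)$, the width is at least $10^{-3}|G|k^{3/2}$, where $G$ is the self-coupling constant. This holds for the coupled KPZ equation, for multi-species interacting diffusions at fixed temperature, and for the sound modes of deterministic Fermi-Pasta-Ulam-Tsingou chains. No monotonicity, integrability or ergodicity is assumed. We also prove that the sum of the Green-Kubo integrals for viscosity and heat conduction diverges polynomially in every unpinned chain with a polynomial potential. If the chain is perturbed by momentum exchanges at any positive rate, the thermal conductivity itself diverges polynomially. The matching upper bounds remain open.
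\end{abstract}

\maketitle

\section{Introduction}
The slope $u=(u^1,\ldots,u^d)$ of a solution of the coupled Kardar-Parisi-Zhang (KPZ) equation satisfies
\begin{equation}\label{eq:sbe}
\partial_tu^i=\frac12\partial_x^2u^i-\Gamma^i_{ab}\,\partial_x(u^au^b)+\partial_x\dot W^i .
\end{equation}
The system goes back to \cite{EK}. When the tensor $\Gamma$ is symmetric in all indices, white noise is invariant \cite{FH,GP}. Hayashi \cite{Ha} derived \eqref{eq:sbe} from multi-species interacting diffusions with a single-site potential, by letting the temperature diverge with the size of the system. Derivations of coupled or decoupled Burgers equations from particle systems can be found in \cite{BFS,CGMO,DS}. In all these works the effective nonlinearity tends to zero.

Behind them lies a prediction about systems with fixed parameters. According to nonlinear fluctuating hydrodynamics \cite{vB,Sp}, a normal mode with velocity $c$ and self-coupling $G\ne0$ spreads over a distance $(|G|t)^{2/3}$ around $ct$. Equivalently, its spectral line at wave number $p$ has width of order $|G||p|^{3/2}$. The same exponent is expected when several modes share a velocity, as in \eqref{eq:sbe}, although the scaling functions are then different \cite{EK,RDKS,SKP}. The prediction covers Hamiltonian systems as well, where it explains the anomalous heat conduction observed in the Fermi-Pasta-Ulam-Tsingou (FPUT) chain \cite{LLP}.

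The exponent has been proved for monotone models with one conservation law \cite{BS,BQS}, including a class of one-species interacting diffusions \cite{LNS}, and for exclusion processes that can be compared with such models \cite{QV}. There are also exact results for an integrable two-species model \cite{CGHSU}. Without these structures, the standard tool is the resolvent method of \cite{LQSY}. It bounds the diffusivity from below by $t^{1/4}$ instead of $t^{1/3}$, and it needs noise. It was applied to a noisy chain with exponential interactions in \cite{BG}. For the FPUT chain with momentum conserving noise, \cite{BBO} obtained the upper bound $t^{1/2}$ on the conductivity and proved divergence in the harmonic case. For deterministic dynamics, Prosen \cite{Pr} and Doyon \cite{Do} bounded transport coefficients from below by means of quadratic functions of the conserved densities. In this way \cite{Do} explains the divergence of the Onsager matrix, and recovers the predicted exponents as bounds under clustering assumptions suggested by superdiffusive scaling.

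In this paper we prove an unconditional lower bound with the KPZ exponent (Theorem \ref{thm:main}). It applies to \eqref{eq:sbe} with any nonzero symmetric tensor. It applies to the diffusions of \cite{Ha} at fixed temperature, without the algebraic constraint and the frame conditions imposed there. It also applies to deterministic chains. We then use the same method to prove polynomial divergence of Green-Kubo integrals in anharmonic chains (Theorems \ref{thm:gk} and \ref{thm:noise}). To our knowledge, no lower bound with the KPZ exponent was known for a Hamiltonian chain or for \eqref{eq:sbe} with a general tensor. We do not prove the matching upper bound.

The idea is as follows. Let $X_t(f)$ and $X_t(g)$ be two normalized averages of the mode on the length scale $1/k$, taken in the moving frame, and consider
\[
\mathcal R(t)=\frac1t\,\E\big[(X_t(g)-X_0(g))\cos X_0(f)\big].
\]
At times of order one, $\mathcal R$ is given by a static computation and has order $Gk^{3/2}$. At infinite time it vanishes. By stationarity, doubling $t$ changes $\mathcal R$ by at most $1/(2t)$ times the product of the $L^2$ norms of the increments of $X(g)$ and $\cos X(f)$. Since the cosine is Lipschitz, both norms are controlled by the two-point function. Hence the two-point function has to account for a total change of order $Gk^{3/2}$. The cosine plays the role of the quadratic observables of \cite{Pr,Do}, but it requires no estimate of a four-point function. The summation over dyadic times is the one familiar from Young's integral \cite{Yo}.

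\subsection*{Organization of the Paper}
Section \ref{sec:model} describes the models and states the results. Section \ref{sec:key} contains the doubling inequality and the static computation, and Section \ref{sec:width} deduces the bound on the width. Section \ref{sec:cone} establishes locality estimates for the chain, which are used in Section \ref{sec:gk} to study the Green-Kubo integrals. Section \ref{sec:noise} treats the chain with noise.

\subsection*{Notations}
Repeated indices of $\Gamma$ are summed. We write $\|\cdot\|$ for the norm of $L^2(\R)$ and $\|\cdot\|_2$ for the $L^2$ norm of a random variable. The Fourier transform is $\hat f(p)=\int e^{-ipx}f(x)dx$. Constants $C$ depend on the model and may change between occurrences.

\section{Model and Result}\label{sec:model}

\subsection{Coupled KPZ Equation}
We use the notion of energy solution from \cite{GJ}, on the whole line. For a Schwartz function $\varphi$ and $\iota_{\varepsilon,x}=\varepsilon^{-1}\mathbf 1_{[x,x+\varepsilon)}$, put
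\[
\mathcal A^{\varepsilon,ab}_t(\varphi)=\int_0^t\!\int_\R\big(u^a_s(\iota_{\varepsilon,x})u^b_s(\iota_{\varepsilon,x})-\varepsilon^{-1}\delta_{ab}\big)\varphi'(x)\,dx\,ds .
\]

\begin{definition}\label{def:energy}
A continuous $\mathcal S'(\R)^d$-valued process $u$ is a \emph{homogeneous energy solution} of \eqref{eq:sbe} if the following hold.
\begin{enumerate}
\item Its law is invariant under shifts of space and time, and $u_0^1,\ldots,u_0^d$ are independent white noises of variance one.
\item $\|\mathcal A^{\varepsilon,ab}_t(\varphi)-\mathcal A^{\delta,ab}_t(\varphi)\|_2^2\le Ct\varepsilon\|\varphi'\|^2$ for $0<\delta<\varepsilon<1$. The limit as $\varepsilon\to0$ is denoted by $\mathcal A^{ab}_t(\varphi)$.
\item $u^i_t(\varphi)-u^i_0(\varphi)-\frac12\int_0^tu^i_s(\varphi'')ds-\Gamma^i_{ab}\mathcal A^{ab}_t(\varphi)$ is a martingale in the filtration of $u$, with quadratic variation $t\|\varphi'\|^2$.
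\end{enumerate}
\end{definition}

Our result holds for every such solution, so uniqueness plays no role.

\subsection{Model Description}
On the lattice we need only one conservation law and a product invariant measure. The system may have any number of other conserved quantities.

\begin{assumption}\label{ass}
The law of $(\eta_x(t))_{x\in\Z,t\ge0}$ is invariant under shifts of space and time, and the variables $\eta_x(0)$ are independent. There are functions $q_x=q(\eta_x)$ and $j_x=j(\eta_x,\eta_{x+1})$ with finite fourth moments such that $\E q_0=0$, $\E q_0^2=1$ and
\[
q_x(t)-q_x(0)=\int_0^t(j_{x-1}-j_x)(s)\,ds+M_{x-1}(t)-M_x(t).
\]
Here the $M_x$ are orthogonal martingales in a filtration to which $\eta$ is adapted, and $\E M_x(t)^2=Dt$ with $D\ge0$.
\end{assumption}

The first model we have in mind is that of \cite{Ha}, namely the $\R^d$-valued diffusions
\begin{equation}\label{eq:diff}
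du_x=\big(\nabla V(u_{x-1})-\nabla V(u_x)\big)dt+dB_x-dB_{x-1},\qquad x\in\Z .
\end{equation}
The second is the unpinned anharmonic chain. Its state is $\eta_x=(r_x,v_x)\in\R^2$ and its generator is $L_{\rm H}+\gamma L_{\rm S}$, where $\gamma\ge0$ and
\[
L_{\rm H}=\sum_x\Big((v_{x+1}-v_x)\partial_{r_x}+\big(V'(r_x)-V'(r_{x-1})\big)\partial_{v_x}\Big),\qquad
L_{\rm S}F=\sum_x\big(F^{x,x+1}-F\big).
\]
Here $F^{x,x+1}$ is obtained by exchanging $v_x$ and $v_{x+1}$. For the chain, $V$ is any polynomial of even degree at least two with positive leading coefficient. The case $\gamma=0$ is the deterministic FPUT chain. The infinite dynamics is constructed in Section \ref{sec:cone}.

\subsection{Invariant Measure and Static Quantities}
Under Assumption \ref{ass}, define the velocity, the reduced current and the self-coupling by
\begin{equation}\label{eq:cG}
c=\E[j_0(q_0+q_1)],\qquad \hj_x=j_x-\E j_0-cq_x,\qquad G=\tfrac12\E\big[\hj_0\,(q_0+q_1)^2\big].
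\end{equation}
When $q$ is a normal mode of the Euler equations, $G$ is the diagonal coupling constant of \cite{Sp}. For \eqref{eq:sbe}, we fix a unit vector $e\in\R^d$, consider the mode $q=e\cdot u$, and put $c=0$ and $G=\Gamma^i_{ab}e_ie_ae_b$. If $\Gamma$ is symmetric and nonzero, then $G\neq0$ for almost every $e$.

The chain is started from the product measure with one-site density proportional to $\exp(-(\mathsf e_x+Pr_x)/T)$. Here $\mathsf e_x=v_x^2/2+V(r_x)$, and the temperature $T>0$ and the pressure $P\in\R$ are arbitrary. The pressure fluctuation $\fp_x=-V'(r_x)-P$ satisfies
\begin{equation}\label{eq:ibp}
\E[\fp_0\,\phi(r_0)]=-T\,\E[\phi'(r_0)] .
\end{equation}
Let $\bar\fp_x=b_1(r_x-\E r_x)+b_2(\mathsf e_x-\E\mathsf e_x)$ be the orthogonal projection of $\fp_x$ on the span of the centered stretch and energy. By \eqref{eq:ibp}, it is nonzero and $\E\bar\fp_0^2=T(b_2P-b_1)$. The heat current, the stress current and the sound mode are
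\[
\fh_x=\fp_xv_{x+1},\qquad \fs_x=\fp_x-\bar\fp_x,\qquad q_x=\frac{\bar\fp_x+cv_x}{c\sqrt{2T}},\qquad\text{where } c=(b_2P-b_1)^{1/2}.
\]
The currents of $r$, $v$ and $\mathsf e$ from $x$ to $x+1$ are, respectively,
\[
-v_{x+1},\qquad \fp_x+P+\gamma(v_x-v_{x+1}),\qquad \fh_x+Pv_{x+1}+\tfrac\gamma2(v_x^2-v_{x+1}^2).
\]
Thus the sound mode satisfies Assumption \ref{ass}, its velocity in the sense of \eqref{eq:cG} is $c$, and
\begin{equation}\label{eq:jchain}
\hj_x=\frac{b_2\fh_x+c\,\fs_x}{c\sqrt{2T}}+w(v_{x+1})-w(v_x)
\end{equation}
for a polynomial $w$. We also note that, for every potential,
\begin{equation}\label{eq:overlap}
\E[\fh_0(q_0+q_1)]=0,\qquad \E[\fh_0(q_0+q_1)^2]=2\E[\fp_0q_0]\,\E[v_1q_1]=cT>0 .
\end{equation}

\subsection{Main Results}
Let $S_t$ be the two-point function of the mode. On the lattice, $S_t=\sum_x\E[q_x(t)q_0(0)]\delta_x$. For \eqref{eq:sbe}, it is the distribution $\E[q(t,x)q(0,0)]$. By the Cauchy-Schwarz inequality, convolution with $S_t$ is a contraction in $L^2$. Hence $\hat S_t$ is a function bounded by one. We define
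\begin{equation}\label{eq:W}
\Delta(p,t)=1-\operatorname{Re}\big(e^{icpt}\hat S_t(p)\big)\in[0,2],\qquad
W(p)=\int_1^\infty\Delta(p,t)\,\frac{dt}{t^2}.
\end{equation}
Both are even in $p$. The quantity $W(p)$ is the mean width of the spectral line. Indeed, let $\sigma_p(d\omega)$ be the dynamic structure factor, with frequencies measured from the center $cp$ of the line. Then $\Delta(p,t)=\int(1-\cos\omega t)\sigma_p(d\omega)$, so $W(p)$ is comparable to $\int\min(|\omega|,1)\sigma_p(d\omega)$. Diffusive relaxation gives $W(p)\asymp p^2\log(1/|p|)$. Scaling with a dynamical exponent $z\in(1,2)$ gives $W(p)\asymp|p|^z$, up to a possible logarithm.

\begin{theorem}\label{thm:main}
Consider a system satisfying Assumption \ref{ass}, or a homogeneous energy solution of \eqref{eq:sbe}, and suppose that $G\ne0$. There is $c_0>0$ such that, for all $0<k\le\min(1,c_0G^2)$,
\[
\operatorname{Leb}\big\{p\in(0,k):\ W(p)\ge10^{-3}|G|\,k^{3/2}\big\}\ \ge\ \frac k4 .
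\]
On the lattice, $c_0$ depends only on upper bounds for $D$ and the fourth moments of $q$ and $j$.
\end{theorem}

To state a consequence in position space, let $\mathcal M_m(t)=\int|x-ct|^m|S_t|(dx)$. We set $\mathcal M_m(t)=\infty$ if $S_t$ is not a finite signed measure.

\begin{corollary}\label{cor:moments}
In the setting of Theorem \ref{thm:main}, let $3/2<m\le2$ and $t_0\ge1$. For all large $\tau$,
\[
\int_{t_0}^\tau\mathcal M_m(t)\frac{dt}{t^2}\ge\frac1{2\tau}\Big(\frac{|G|\tau}{4000}\Big)^{2m/3}.
\]
In particular, $\limsup_{t\to\infty}t^{-2/3}\mathcal M_m(t)^{1/m}>0$.
\end{corollary}

The next two theorems concern the chain and do not require $G\ne0$. For $\fa\in\{\fh,\fs\}$, write $C_\fa(x,t)=\E[\fa_x(t)\fa_0(0)]$. Up to constant factors and a finite contribution of the noise, the thermal conductivity and the viscosity are the limits as $\lambda\to0$ of
\[
\kappa(\lambda)=\int_0^\infty e^{-\lambda t}\sum_xC_\fh(x,t)\,dt,\qquad
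\zeta(\lambda)=\int_0^\infty e^{-\lambda t}\sum_xC_\fs(x,t)\,dt .
\]
The corresponding integrals at wave number $p$, in the frame of the sound wave, are
\[
K_\fa(p,t)=2\int_0^t\Big(1-\frac st\Big)\sum_x\cos\big(p(x-cs)\big)C_\fa(x,s)\,ds .
\]
All these quantities are nonnegative. Put $K(t)=\sup_{|p|\le t^{-2/3}}(K_\fh+K_\fs)(p,t)$.

\begin{theorem}\label{thm:gk}
Consider the chain with any $V$, $T$, $P$ and any $\gamma\ge0$.
\begin{enumerate}
\item There is $c_1>0$ such that $\sum_{n=0}^NK(2^n)\ge c_12^{N/3}$ for all large $N$. In particular, $\limsup_{t\to\infty}t^{-1/3}K(t)>0$.
\item Suppose that $\kappa(\lambda)+\zeta(\lambda)=O(\lambda^{-\alpha})$ as $\lambda\to0$, for some $\alpha\in[0,1/2]$. Then, for every $\varepsilon>0$ and all small $\lambda$,
\[
\kappa(\lambda)\ge\lambda^{-\frac{1-\alpha}{3-\alpha}+\varepsilon}.
\]
\item For every $\alpha<2-\sqrt3=0.267\ldots$, we have $\limsup_{\lambda\to0}\lambda^{\alpha}\big(\kappa(\lambda)+\zeta(\lambda)\big)=\infty$.
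\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:noise}
Consider the chain with any $V$, $T$, $P$ and any $\gamma>0$. For every $\varepsilon>0$ and all small $\lambda$,
\[
\lambda^{-1/5+\varepsilon}\le\kappa(\lambda)\le C\lambda^{-1/2}.
\]
In particular, the Green-Kubo thermal conductivity is infinite.
\end{theorem}

The new part of Theorem \ref{thm:noise} is the lower bound. The upper bound is of the type proved in \cite{BBO}.

\begin{remark}
The exponents in Theorem \ref{thm:main}, Corollary \ref{cor:moments} and Theorem \ref{thm:gk}(1) are the ones predicted when $G\ne0$. These bounds are integrated in time. They concern the mean width and moments of order above $3/2$, and they do not by themselves bound the variance of the height function. At wave number exactly zero, the exponents $2-\sqrt3$ and $1/5$ fall short of the predicted $1/3$. For $\gamma=0$, our unconditional statement concerns $\kappa+\zeta$ and not $\kappa$ alone.
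\end{remark}

\subsection{Examples}

\begin{example}[Interacting diffusions]\label{ex:diff}
Consider a solution of \eqref{eq:diff} which is stationary in space and time, with independent sites of density proportional to $e^{-V(u)+\mu\cdot u}$. Assume that $V$ is smooth and that $u_0$ and $\nabla V(u_0)$ have fourth moments. For the potentials of \cite{Ha}, such solutions arise as limit points of the periodic systems. The normal modes are $q_x=e\cdot(u_x-\E u_x)/\sigma$, where $e$ is a unit eigenvector of the covariance matrix of $u_0$ with eigenvalue $\sigma^2$. The current is $j_x=e\cdot\nabla V(u_x)/\sigma$, and integration by parts gives
\[
c=\sigma^{-2},\qquad G=-\frac{\E q_0^3}{2\sigma^2}.
\]
Thus Theorem \ref{thm:main} applies to every normal mode with nonzero skewness, whether or not its velocity is shared by other modes.

For the potential $V_\beta(u)=\beta^{-2}V(\beta u)$ of \cite{Ha}, the moments are bounded uniformly in small $\beta$, and $G=\frac\beta2\partial_e^3V(0)+O(\beta^2)$. If this third derivative stays away from zero, the theorem covers all lengths above a constant multiple of $\beta^{-2}$. This is the length at which \eqref{eq:sbe} is derived in \cite{Ha}.
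\end{example}

\begin{example}[Sound modes]
By \eqref{eq:jchain} and \eqref{eq:overlap}, the sound mode of the chain has
\[
G=\frac{b_2T+\E[\fs_0q_0^2]}{2\sqrt{2T}},
\]
which is real analytic in $(T,P)$. Suppose that $\deg V\ge4$. For large $P$, the function $V(r)+Pr$ has a unique minimum $r_*$, with $V_2=V''(r_*)>0$ and $V_3=V'''(r_*)\ne0$. Write $y=V_2^{1/2}(r_0-r_*)$ and let $T\to0$. By Laplace's method, $(y,v_0)/\sqrt T$ tends to a standard Gaussian vector and $b_2\to-V_3/(2V_2)$. To leading order, $\fs_0$ is a multiple of $y^2-v_0^2$ and $q_0=(v_0-y)/\sqrt{2T}$. Hence $\E[\fs_0q_0^2]=o(T)$, and $G$ does not vanish identically. Theorem \ref{thm:main} therefore applies to every anharmonic polynomial chain, for almost every $(T,P)$.
\end{example}

\begin{example}[Sharpness]
For \eqref{eq:sbe} with $d=1$ and $\Gamma\neq0$, it is proved in \cite{BQS} that $S_t$ is a probability measure whose second moment is of order $t^{4/3}$ for large $t$. Then $\Delta(p,t)\le\min(2,Cp^2t^{4/3})$ for $t\ge1$, and so $W(p)\le C|p|^{3/2}$. The exponents in Theorem \ref{thm:main} and Corollary \ref{cor:moments} cannot be improved.
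\end{example}

\subsection{Proof Outline}
For $0<k\le1$, let $\mathcal B_k$ be the space of real $f\in L^2(\R)$ with $\hat f$ supported in $[-k,k]$. For $f,h\in\mathcal B_k$ we have $\sup|f|\le k^{1/2}\|f\|$ and $\|f'\|\le k\|f\|$. By Poisson summation, for all $y\in\R$,
\begin{equation}\label{eq:poisson}
\sum_{x\in\Z}f(x-y)^2=\|f\|^2,\qquad\sum_{x\in\Z}(hf^2)(x-y)=\int hf^2 .
\end{equation}

On the lattice, let $\xi$ be uniform on $[0,1)$ and independent of the process. For a centered function $\fa_x=\fa(\eta_x,\eta_{x+1})$, define the fields in the moving frame
\[
X_t(f)=\sum_xf(x-\xi-ct)\,q_x(t),\qquad J^\fa_t(f)=\sum_xf(x-\xi-ct)\,\fa_x(t).
\]
The random offset makes these processes jointly stationary in $t$. By independence of the sites, $\|X_t(f)\|_2=\|f\|$ and $\|J_t^\fa(f)\|_2\le C\|f\|$. For \eqref{eq:sbe} we put $X_t(f)=e\cdot u_t(f)$. In both cases, Parseval's identity gives
\begin{equation}\label{eq:parseval}
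\|X_t(f)-X_0(f)\|_2^2=\frac1\pi\int|\hat f(p)|^2\Delta(p,t)\,dp .
\end{equation}

Let $g\in\mathcal B_k$ with $\|g\|=1$. We sum the conservation law by parts and use $\|g(\cdot+1)-g-g'\|\le k^2$. The linear part $cq_x$ of the current cancels against the motion of the frame, and we obtain the martingale decomposition
\begin{equation}\label{eq:decomp}
X_t(g)-X_0(g)=\int_0^tJ^{\hj}_s(g')\,ds+\mathcal N_t+\mathcal E_t,\qquad
\|\mathcal N_t\|_2\le Ck\sqrt t,\quad\|\mathcal E_t\|_2\le Ck^2t .
\end{equation}
Here $\mathcal N$ is a martingale. The decomposition also holds for each fixed value of $\xi$.

We will multiply \eqref{eq:decomp} by $\cos X_0(f)$. Lemma \ref{lem:short} computes the expectation for times of order one, and Lemma \ref{lem:double} compares it with its value at large times. This yields Theorem \ref{thm:main}. For Theorem \ref{thm:gk}, we replace the increment of $X(g)$ by the integrated heat current, whose overlap with the cosine never vanishes by \eqref{eq:overlap}.

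\section{The Doubling Inequality and the Taylor Expansion}\label{sec:key}

\begin{lemma}[Doubling inequality]\label{lem:double}
Let $Z_t$ and $Y_t$ belong to a real vector space with a semi-inner product $\langle\cdot,\cdot\rangle$ and seminorm $|\cdot|$. Assume that
\[
\langle Z_{2t}-Z_t,Y_t\rangle=\langle Z_t,Y_0\rangle,\qquad|Z_{2t}-Z_t|=|Z_t| .
\]
Then $\mathcal R(t)=t^{-1}\langle Z_t,Y_0\rangle$ satisfies
\[
|\mathcal R(2t)-\mathcal R(t)|\le\frac{|Z_t|\,|Y_t-Y_0|}{2t}.
\]
\end{lemma}
\begin{proof}
We have $2t(\mathcal R(2t)-\mathcal R(t))=\langle Z_{2t}-Z_t,Y_0\rangle-\langle Z_t,Y_0\rangle=\langle Z_{2t}-Z_t,Y_0-Y_t\rangle$. The claim follows from the Cauchy-Schwarz inequality.
\end{proof}

The hypotheses hold whenever $Z$ is an additive functional of a stationary process and $Y_t$ is an observable of that process at time $t$.

\begin{lemma}\label{lem:static}
Under Assumption \ref{ass}, let $\fa_x=\fa(\eta_x,\eta_{x+1})$ have a finite fourth moment and satisfy $\E\fa_0=\E[\fa_0(q_0+q_1)]=0$. Let $(f_x)$ be a real sequence with $\sum f_x^2=1$ and $\sup|f_x|\le k^{1/2}\le1$. Then, uniformly in $x$,
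\[
\E\Big[\fa_x\cos\sum_yf_yq_y\Big]=-\tfrac12e^{-1/2}\,\E[\fa_0(q_0+q_1)^2]\,f_x^2+O\big(|f_{x+1}-f_x|+k^{1/2}f_x^2\big).
\]
\end{lemma}
\begin{proof}
By independence, the left-hand side is the real part of
\[
\E\big[\fa_0e^{i(f_xq_0+f_{x+1}q_1)}\big]\prod_{y\ne x,x+1}\E e^{if_yq_0}.
\]
Since $|\E e^{isq_0}-e^{-s^2/2}|\le C|s|^3$ and $\sum|f_y|^3\le k^{1/2}$, the product is $e^{-1/2}+O(k^{1/2})$. In the first factor, replacing $f_{x+1}$ by $f_x$ costs $O(|f_{x+1}-f_x|)$. Taylor's formula then gives $-\frac12f_x^2\E[\fa_0(q_0+q_1)^2]+O(|f_x|^3)$, because the terms of order zero and one vanish.
\end{proof}

Combining the lemma with \eqref{eq:poisson} and the Cauchy-Schwarz inequality, we obtain, for $f,h\in\mathcal B_k$ with $\|f\|=1$,
\begin{equation}\label{eq:static}
\E\big[J_0^\fa(h)\cos X_0(f)\big]=-\tfrac12e^{-1/2}\,\E[\fa_0(q_0+q_1)^2]\int hf^2+O(k\|h\|).
\end{equation}

\begin{lemma}\label{lem:short}
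In both settings of Theorem \ref{thm:main}, let $f,g\in\mathcal B_k$ have norm one. Then $\|X_t(f)-X_0(f)\|_2\le Ck\sqrt t$ for $t\le2$. Moreover, uniformly in $t\in[1,2]$,
\[
\frac1t\,\E\big[(X_t(g)-X_0(g))\cos X_0(f)\big]=-e^{-1/2}G\int g'f^2+O(k^2).
\]
\end{lemma}
\begin{proof}
Write $Y_t=\cos X_t(f)$, so that $|Y_t-Y_0|\le|X_t(f)-X_0(f)|$.

On the lattice, the first claim follows from \eqref{eq:decomp}. In the second, the martingale is orthogonal to $Y_0$, and $\mathcal E_t$ contributes $O(k^2)$. For $s\le2$, stationarity gives
\[
\E[J^{\hj}_s(g')Y_0]=\E[J^{\hj}_0(g')Y_0]+\E[J^{\hj}_s(g')(Y_0-Y_s)] .
\]
The last term is $O(k^2)$, and \eqref{eq:static} with $\fa=\hj$ evaluates the first.

For \eqref{eq:sbe}, write $Z_t^\varepsilon=e_i\Gamma^i_{ab}\mathcal A_t^{\varepsilon,ab}(g)=\int_0^tz_s^\varepsilon\,ds$. A Gaussian computation gives $\|z^\varepsilon_s\|_2\le C\varepsilon^{-1/2}\|g'\|$. We use this directly if $\varepsilon\ge\sqrt t/2$. Otherwise we first replace $\varepsilon$ by $\sqrt t/2$, using Definition \ref{def:energy}(2). In both cases
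\begin{equation}\label{eq:34}
\|Z_t^\varepsilon\|_2\le Ct^{3/4}\|g'\|,\qquad t\le2,\quad0<\varepsilon<1 .
\end{equation}
By density, Definition \ref{def:energy} therefore extends to test functions in $\mathcal B_k$, and the first claim follows from its part (3).

Now apply Lemma \ref{lem:double} to $Z^\varepsilon$ and $Y$ at the times $s=2^{-n}t$, $n\ge1$. By \eqref{eq:34} and the first claim, the errors are at most $Ck^2s^{1/4}$, which is summable in $n$. Since $s^{-1}\E[Z^\varepsilon_sY_0]\to\E[z_0^\varepsilon Y_0]$ as $s\to0$, we obtain
\[
t^{-1}\E[Z_t^\varepsilon Y_0]=\E[z_0^\varepsilon Y_0]+O(k^2)
\]
uniformly in $\varepsilon$. Gaussian integration by parts shows that
\[
\E[z_0^\varepsilon Y_0]=-e^{-1/2}G\int g'(x)\Big(\int\iota_{\varepsilon,x}f\Big)^2dx .
\]
We let $\varepsilon\to0$. Finally, in Definition \ref{def:energy}(3) the martingale is orthogonal to $Y_0$, and the linear term is $O(k^2)$ in $L^2$.
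\end{proof}

\section{Lower Bound on the Width}\label{sec:width}
Put $\|f\|_W^2=(2\pi)^{-1}\int|\hat f|^2W\,dp$. By \eqref{eq:W} and \eqref{eq:parseval},
\begin{equation}\label{eq:Wnorm}
2\|f\|_W^2=\int_1^\infty\|X_s(f)-X_0(f)\|_2^2\,\frac{ds}{s^2}.
\end{equation}

\begin{proposition}\label{prop:trilinear}
For all $f,g\in\mathcal B_k$ of norm one,
\[
\Big|G\int g'f^2\Big|\le3\|f\|_W\|g\|_W+Ck^2 .
\]
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem:double} with $Z_t=X_t(g)-X_0(g)$ and $Y_t=\cos X_t(f)$. Since $\|Z_t\|_2\le2$, we have $\mathcal R(t)\to0$ as $t\to\infty$. Write $a(s)=\|Z_s\|_2\|X_s(f)-X_0(f)\|_2$. As the cosine is $1$-Lipschitz,
\[
|\mathcal R(t)|\le\sum_{n\ge0}\frac{a(2^nt)}{2^{n+1}t}.
\]
Integrate over $t\in[1,2]$ against $dt/t$. By Lemma \ref{lem:short}, the Cauchy-Schwarz inequality and \eqref{eq:Wnorm},
\[
e^{-1/2}\log2\,\Big|G\int g'f^2\Big|-Ck^2\le\frac12\int_1^\infty a(s)\frac{ds}{s^2}\le\|f\|_W\|g\|_W .
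\]
It remains to note that $e^{1/2}/\log2<3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $E$ be the set of $p\in(0,k)$ with $W(p)<10^{-3}|G|k^{3/2}$, and suppose that $|E|>3k/4$. Define real functions $f,g\in\mathcal B_k$ of norm one by
\[
\hat f(p)=\Big(\frac\pi{|E|}\Big)^{1/2}\mathbf 1_E(|p|),\qquad\hat g(p)=i\operatorname{sgn}(p)\hat f(p).
\]
Then $\|f\|_W\|g\|_W\le10^{-3}|G|k^{3/2}$. The Fourier transform of $g'$ is $-|p|\hat f(p)$, so
\[
\Big|\int g'f^2\Big|=\frac1{4\pi^2}\iint|p+p'|\,\hat f(p)\hat f(p')\hat f(p+p')\,dp\,dp' .
\]
The integrand is nonnegative, and we keep only the region where $p$ and $p'$ have the same sign. For $s\in E$, the set of $p\in E$ with $s-p\in E$ has measure at least $s-k/2$. Moreover, $E\cap(k/2,k)$ has measure at least $k/4$. Hence
\[
\Big|\int g'f^2\Big|\ge\frac{1}{2\pi^2}\Big(\frac\pi k\Big)^{3/2}\int_Es\Big(s-\frac k2\Big)_+ds
\ge\frac{1}{2\pi^2}\Big(\frac\pi k\Big)^{3/2}\frac{k^3}{64}\ge\frac{k^{3/2}}{230}.
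\]
Since $1/230-3\cdot10^{-3}>10^{-3}$, Proposition \ref{prop:trilinear} gives $|G|\le10^3Ck^{1/2}$. This is impossible if $k\le c_0G^2$ and $c_0$ is small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:moments}]
By Lemma \ref{lem:short} and stationarity, $\|X_t(f)-X_0(f)\|_2\le Ckt\|f\|$ for $t\ge1$ and $f\in\mathcal B_k$. Thus \eqref{eq:parseval} gives $\Delta(p,t)\le Cp^2t^2$ for almost every $|p|\le1$. If $\mathcal M_m(t)<\infty$, it follows that $S_t$ has total mass one, and then
\[
\Delta(p,t)=\int\big(1-\cos p(x-ct)\big)S_t(dx)\le2|p|^m\mathcal M_m(t).
\]
Choose $k$ such that $10^{-3}|G|k^{3/2}=4/\tau$. For $p\in(0,k)$, the times $t>\tau$ contribute at most $2/\tau$ to $W(p)$. The times $t<t_0$ contribute at most $Ct_0k^2\le1/\tau$ when $\tau$ is large. By Theorem \ref{thm:main}, the remaining times contribute at least $1/\tau$ for a set of $p$ of positive measure. Therefore $2k^m\int_{t_0}^\tau\mathcal M_m(t)t^{-2}dt\ge1/\tau$, which is the first claim. The second follows because $2m/3>1$.
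\end{proof}

\section{Locality Estimates for the Chain}\label{sec:cone}

\subsection{The Light Cone}
Let $\omega_x$ consist of $\eta_x(0)$ and the Poisson clock of rate $\gamma$ on the bond $(x,x+1)$. The $\omega_x$ are independent and identically distributed. Let $\eta^R$ be the stationary chain on the ring $\{-R,\ldots,R\}$ driven by $(\omega_x)_{|x|\le R}$. Estimates of the following type are classical for $\gamma=0$; see \cite{BCDM} for a sharper one.

\begin{lemma}\label{lem:cone}
For every $\varepsilon>0$ and $n\ge1$ there is $C$ with the following property. If $t\ge1$, $R'\ge R\ge t^{1+\varepsilon}$, $s\le t$ and $|x|\le R/2$, then
\[
\|\eta^R_x(s)-\eta^{R'}_x(s)\|_{L^n}\le CR^{-n}.
\]
\end{lemma}
\begin{proof}
Fix a small $\delta>0$. For even $m$, stationarity shows that the expected total variation of $|\eta_x(\cdot)|^m$ on $[0,t]$ is at most $C_mt$. Hence, outside an event whose probability is smaller than any power of $R$, two things hold. First, all coordinates of both chains at sites $|x|\le R$ are bounded by $R^\delta$ up to time $t$. Second, in each interval $[i,i+1]$ with $i\le t$, the bonds that ring split $\{-R,\ldots,R\}$ into clusters of length at most $R^\delta$. The exceptional event is negligible by H\"older's inequality.

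On the good event, $V'$ has Lipschitz constant at most $\Lambda=CR^{\delta\deg V}$ on the relevant range. Let $d_x(s)$ be the distance between the two chains at $x$ in the maximum norm, and put
\[
d(s)=\max\Big(2R^\delta e^{1-R^{1-\delta}},\ \max_{|x|\le R}e^{-|x|/R^\delta}d_x(s)\Big).
\]
During one unit interval, replace the weight $e^{-|x|/R^\delta}$ by its maximum over the cluster of $x$. This changes the weights by bounded factors, and neighboring weights remain comparable. On the clusters containing $\pm R$, the weighted distance is bounded by the first entry of $d$. On the other clusters, exchanges only permute velocity differences carrying the same weight. By Gronwall's inequality, $d$ grows by a factor at most $e^{C\Lambda}$ per unit interval. Since $d_x(0)=0$, we obtain for $|x|\le R/2$
\[
d_x(s)\le CR^\delta\exp\big(C\Lambda t-R^{1-\delta}/2\big).
\]
For $\delta$ small in terms of $\varepsilon$, we have $\Lambda t=o(R^{1-\delta})$, and the lemma follows.
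\end{proof}

We define the infinite chain as the limit of $\eta^R$. It solves the equations of motion, it is stationary in space and time, and it is a function of $\omega$ that commutes with translations.

We say that a family of random variables has \emph{range} $R_0$ if, for all $n$ and $R\ge R_0$, each of them is within $C_nR^{-n}$ in $L^2$ of a function of $(\omega_x)_{|x|\le R}$. The number $R_0$ may vary within the family, but $C_n$ may not. By Lemma \ref{lem:cone}, a smooth local observable with polynomially growing derivatives, evaluated at times $s\le t$, has range $t^{1+\varepsilon}$.

Let $A$ and $B$ be centered and of range $R_0$, and let $A_x$ denote the translate of $A$ by $x$. Set
\[
\ip{A,B}=\sum_x\E[A_xB],\qquad\tn A_p^2=\sum_xe^{ipx}\E[A_xA],\qquad\tn A=\tn A_0 .
\]
These forms are invariant under time shifts, and $\tn{A_1-A}=0$. Let $\Pi$ be the difference of the conditional expectations given $(\omega_y)_{y\le0}$ and given $(\omega_y)_{y<0}$. Expanding in martingale differences gives
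\begin{equation}\label{eq:U}
\tn A_p=\|U_A(p)\|_2,\qquad U_A(p)=\sum_xe^{ipx}\,\Pi A_x .
\end{equation}
We have $\sum_x\|\Pi A_x\|_2^2=\|A\|_2^2$, and $\|\Pi A_x\|_2\le C_n|x|^{-n}$ for $|x|>2R_0$. Consequently,
\begin{equation}\label{eq:range}
\tn A_p\le CR_0^{1/2}\|A\|_2+C_nR_0^{-n}.
\end{equation}

\subsection{From Wave Number Zero to Small Wave Numbers}
For $\fa\in\{\fh,\fs\}$, put $I^\fa_t=\int_0^t\fa_0(s)ds$. The next lemma shows that a bound on the total current controls all wavelengths larger than $t$.

\begin{lemma}\label{lem:bernstein}
Suppose that $\tn{I^\fa_t}\le Ct^\theta$ for $t\ge1$, where $\theta>0$. Then, for every $\varepsilon>0$ and $t\ge1$,
\[
\Phi(t):=\sup_{|p|\le1/t}\tn{I^\fa_t}_p\le C_\varepsilon t^{\theta+\varepsilon}.
\]
\end{lemma}
\begin{proof}
Let $R=t^{1+\varepsilon}$, and let $U$ be the function \eqref{eq:U} for $A=I^\fa_t$. Take a smooth compactly supported $\chi$ equal to one on $[-2,2]$. Up to an error $O(1)$, the derivative $U'$ is the convolution of $U$ with the kernel whose Fourier transform is $ix\chi(x/R)$. This kernel is bounded by $C_nR^2(1+R|p|)^{-n}$. Its mass outside $|p|\le1/(2t)$ is smaller than any power of $t$, while $\|U\|_2\le CtR^{1/2}$ everywhere by \eqref{eq:range}. Hence
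\[
\|U'(p)\|_2\le CR\,\Phi(t)+C\qquad\text{for }|p|\le1/(2t).
\]
For an integer $N\ge2$, stationarity gives $\tn{I^\fa_{Nt}}_p\le N\|U(p)\|_2$. Integrating $U'$ from $0$ to $p$, where $|p|\le1/(Nt)$, we obtain
\[
\Phi(Nt)\le CNt^\theta+C_\varepsilon t^\varepsilon\Phi(t).
\]
Let $\theta_*=\limsup_{t\to\infty}\log\Phi(t)/\log t<\infty$, and fix $\delta\in(0,1)$. For a large time $\tau$, take $N=\lceil\tau^\delta\rceil$ and $t=\tau/N$. This gives
\[
\theta_*\le\max\big(\theta+\delta,\ (1-\delta)(\theta_*+\varepsilon)\big).
\]
Letting $\varepsilon\to0$, we see that $\theta_*\le0$ or $\theta_*\le\theta+\delta$. Since $\delta$ is arbitrary, $\theta_*\le\theta$.
\end{proof}

\section{Divergence of the Green-Kubo Integrals}\label{sec:gk}
In this section we prove Theorem \ref{thm:gk}. Fix a Schwartz function $f_1\in\mathcal B_1$ of norm one with $\hat f_1\ge0$ and $\hat f_1(0)>0$. Put $f(x)=k^{1/2}f_1(kx)$. Then $\|f\|=1$, and $\int f^3$ is a positive multiple of $k^{1/2}$. The gradient term in \eqref{eq:jchain} contributes $O(k^2t)$ to \eqref{eq:decomp}. Thus, for $t\le k^{-2}$ and for random or fixed $\xi$,
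\begin{equation}\label{eq:incr}
\|X_t(f)-X_0(f)\|_2\le C\sum_{\fa=\fh,\fs}\Big\|\int_0^tJ_s^\fa(f')ds\Big\|_2+Ck\sqrt t .
\end{equation}

\subsection{Small Wave Numbers}
We prove part (1). For $h\in\mathcal B_k$, Parseval's identity reads
\[
\Big\|\int_0^tJ^\fa_s(h)ds\Big\|_2^2=\frac t{2\pi}\int|\hat h(p)|^2K_\fa(p,t)\,dp .
\]
Let $\tau=2^N$ and $k=\tau^{-2/3}$. Put $Z_t=\int_0^tJ_s^\fh(f)ds$ and $Y_t=\cos X_t(f)$. For $t\le\tau$ we have $k\le t^{-2/3}$. Hence, by \eqref{eq:incr},
\[
\|Z_t\|_2^2\le tK(t),\qquad\|Y_t-Y_0\|_2^2\le Ck^2t\,(1+K(t)).
\]
As in the proof of Lemma \ref{lem:short}, $\mathcal R(1)=\E[J_0^\fh(f)Y_0]+O(k)$. By \eqref{eq:static} and \eqref{eq:overlap}, it follows that $|\mathcal R(1)|\ge k^{1/2}/C=\tau^{-1/3}/C$ for large $N$. We sum Lemma \ref{lem:double} over $t=1,2,4,\ldots,\tau/2$ and use $|\mathcal R(\tau)|\le(K(\tau)/\tau)^{1/2}$. With $\mathcal K=\sum_{n=0}^NK(2^n)$, this gives
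\[
\tau^{-1/3}\le C\tau^{-2/3}(N+\mathcal K)+C(\mathcal K/\tau)^{1/2}.
\]
Therefore $\mathcal K\ge c_1\tau^{1/3}$ for large $N$.

\subsection{Wave Number Zero}
We prove parts (2) and (3). Let $\mathfrak m$ be the spectral measure of $t\mapsto\sum_xC_\fh(x,t)$. Then
\[
\tn{I^\fh_s}^2=\int\frac{2-2\cos\omega s}{\omega^2}\,\mathfrak m(d\omega),\qquad
\kappa(\lambda)=\int\frac{\lambda}{\lambda^2+\omega^2}\,\mathfrak m(d\omega).
\]
It follows that
\begin{equation}\label{eq:laplace}
\sup_{s\le1/\lambda}\tn{I_s^\fh}^2\le\frac{5\kappa(\lambda)}\lambda,\qquad
\kappa(\lambda)=\frac{\lambda^2}2\int_0^\infty e^{-\lambda s}\tn{I^\fh_s}^2ds .
\end{equation}
The same relations hold for $\fs$ and $\zeta$. Under the hypothesis of (2), we thus have $\tn{I_t^\fa}\le Ct^\theta$ for $t\ge1$ and both currents, where $\theta=(1+\alpha)/2\in[1/2,3/4]$.

Let $\ell=1/k$ be a large power of two, and take $\xi=0$. Below, $\lesssim$ means an inequality up to a factor $C_\varepsilon\ell^\varepsilon$, for every $\varepsilon>0$. Integration by parts in time gives
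\[
\int_0^tJ_s^\fa(f')ds=\sum_xf'(x-ct)(I_t^\fa)_x+c\int_0^t\sum_xf''(x-cs)(I_s^\fa)_x\,ds .
\]
For $h\in\mathcal B_k$ we have $\|\sum_xh(x)A_x\|_2\le\|h\|\sup_{|p|\le k}\tn A_p$. So Lemma \ref{lem:bernstein} and \eqref{eq:incr} yield
\begin{equation}\label{eq:local}
\|X_t(f)-X_0(f)\|_2\lesssim\ell^{-1}(1+t)^\theta,\qquad0\le t\le\ell .
\end{equation}

Now let $Y_t$ be the centered version of $\cos\sum_xf(x)q_x(t)$. Translating $Y_t$ by $\lfloor ct\rfloor$ does not affect the seminorm $\tn\cdot$. After this translation, the argument of the cosine is within $k$ of $X_t(f)$ in $L^2$. For $t\le\ell$, these variables have range $\ell^{1+\varepsilon}$. By \eqref{eq:range} and \eqref{eq:local}, we obtain $\tn{Y_0}\lesssim\ell^{1/2}$ and the first line of
\begin{equation}\label{eq:Yslow}
\tn{Y_t-Y_0}\lesssim
\begin{cases}
\ell^{-1/2}(1+t)^\theta,&0\le t\le\ell,\\
t\,\ell^{\theta-3/2},&t\in\ell\mathbb N .
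\end{cases}
\end{equation}
The second line follows from the first by stationarity and the triangle inequality.

We apply Lemma \ref{lem:double} with the product $\ip{\cdot,\cdot}$ and $Z_t=I_t^\fh$. Since $\sum_x|f(x+1)-f(x)|\le Ck^{1/2}$, Lemma \ref{lem:static} and \eqref{eq:overlap} give $\ip{\fh_0,Y_0}\to-\frac12e^{-1/2}cT$ as $\ell\to\infty$. By \eqref{eq:Yslow} for $t\le1$, the number $\mathcal R(1)$ has the same nonzero limit.

Let $\tau$ be the largest power of two not exceeding $\ell^{2-\theta}$, and put $I_*=\sup_{t\le\tau}\tn{I_t^\fh}$. Then
\[
|\mathcal R(\tau)|\lesssim I_*\ell^{1/2}/\tau\lesssim I_*\ell^{\theta-3/2}.
\]
By \eqref{eq:Yslow}, each dyadic time $t\in[\ell,\tau)$ contributes an error of at most the same order in Lemma \ref{lem:double}. Each dyadic time $1\le t<\ell$ contributes
\[
\lesssim\min(I_*,t^\theta)\,t^{\theta-1}\ell^{-1/2}\le I_*^{(2\theta-1)/\theta}\ell^{-1/2}.
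\]
There are $O(\log\ell)$ dyadic times, so
\begin{equation}\label{eq:final}
1\lesssim I_*\ell^{\theta-3/2}+I_*^{(2\theta-1)/\theta}\ell^{-1/2}.
\end{equation}
For $\theta\in[1/2,3/4]$ we have $(3/2-\theta)(2\theta-1)\le\theta/2$. If $I_*\le\ell^{3/2-\theta-\delta}$ with $\delta>0$, both terms in \eqref{eq:final} are therefore bounded by negative powers of $\ell$. This is impossible for large $\ell$. Hence $I_*>\ell^{3/2-\theta-\delta}$ for all large dyadic $\ell$.

Given a small $\lambda$, choose $\ell$ such that $\tau\le1/\lambda\le C\tau$. By \eqref{eq:laplace},
\[
\kappa(\lambda)\ge\lambda I_*^2/5\ge\ell^{1-\theta-2\delta}/C .
\]
Since $\ell\asymp\lambda^{-1/(2-\theta)}$ and $(1-\theta)/(2-\theta)=(1-\alpha)/(3-\alpha)$, this proves (2).

If (3) failed, the hypothesis of (2) would hold with some $\alpha\in[0,2-\sqrt3)$. Comparing the two bounds on $\kappa$ would give $\alpha\ge(1-\alpha)/(3-\alpha)$, that is, $\alpha^2-4\alpha+1\le0$. This contradicts $\alpha<2-\sqrt3$, and the proof of Theorem \ref{thm:gk} is complete. \qed

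\section{The Chain with Conservative Noise}\label{sec:noise}
By \eqref{eq:laplace} and Theorem \ref{thm:gk}(2) with $\alpha=1/2$, Theorem \ref{thm:noise} follows from the next proposition. The main point is the bound for the stress. The noise does not act on the stretches, so this bound has to use the Hamiltonian part of the generator.

\begin{proposition}\label{prop:upper}
If $\gamma>0$, then $\tn{I^\fh_t}^2+\tn{I^\fs_t}^2\le Ct^{3/2}$ for $t\ge1$.
\end{proposition}
\begin{proof}
Let $m=\lceil\sqrt t\,\rceil$. Call a centered local function $A$, possibly depending on $m$, \emph{good} if $\tn{\int_0^tA(s)ds}^2\le C(mt+t^2/m)$. Linear combinations and translates of good functions are good. We have to show that $\fh_0$ and $\fs_0$ are good.

\emph{Step 1: three classes of good functions.} First, $A$ is good if $\tn A^2\le C/m$, by stationarity.

Second, $H$ is good if it is odd under the exchange of $v_0$ and $v_1$ and $\|H\|_2^2\le Cm$. Indeed, on a ring of $N$ sites,
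\[
\E\Big[F\sum_xH_x\Big]=\frac12\sum_x\E\big[H_x(F-F^{x,x+1})\big]\le CN^{1/2}\|H\|_2\,\E[-FL_{\rm S}F]^{1/2}.
\]
For a stationary Markov process, the variance of $\int_0^tA(s)ds$ is at most $24t\|A\|_{-1}^2$, where $\|\cdot\|_{-1}$ is the norm dual to the Dirichlet form \cite[Lemma 2.4]{KLO}. We apply this to $\sum_xH_x$, divide by $N$, and let $N\to\infty$ using Lemma \ref{lem:cone}. The result is $\tn{\int_0^tH(s)ds}^2\le Ct\|H\|_2^2$.

Third, let $a(\eta_0)$ and $b(v_1)$ be fixed centered smooth functions with polynomially growing derivatives. Then their product is good. To see this, write
\[
a(\eta_0)b(v_1)=\frac1m\sum_{z=1}^ma(\eta_0)b(v_z)+\sum_{z=1}^{m-1}\frac{m-z}m\,a(\eta_0)\big(b(v_z)-b(v_{z+1})\big).
\]
The first sum belongs to the first class. After translating its $z$-th term by $-z$, the second sum becomes $(b(v_0)-b(v_1))\sum_z\frac{m-z}ma(\eta_{-z})$, which belongs to the second class. In particular, $\fh_0=\fp_0v_1$ is good.

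\emph{Step 2: a representation of the stress.} Write $\fs_0=\psi(r_0)-\frac{b_2}2(v_0^2-T)$, where $\psi$ is a centered polynomial. Let $\varrho$ be the density of $r_0$, and define
\[
\phi(r)=\frac1{T\varrho(r)}\int_{-\infty}^r\psi(y)\varrho(y)\,dy .
\]
Then $T\phi'+\fp\phi=\psi$. Since $\psi$ is centered, $\phi$ and its derivatives grow at most polynomially. The function $\fs_0$ is orthogonal to $r_0$ and $\mathsf e_0$. By \eqref{eq:ibp}, the first relation gives $0=\E[\psi r_0]=-T\E\phi$. The second then gives
\[
0=\E[\psi V]-\tfrac12b_2T^2=-T^2\E\phi'-\tfrac12b_2T^2 .
\]
Thus $\phi$ is centered, and
\begin{equation}\label{eq:stress}
\fs_0=\fp_0\phi(r_0)+T\phi'(r_0)+(\E\phi')(v_0^2-T).
\end{equation}

\emph{Step 3: a corrector.} Let $w_z=(m+1-z)/m$ for $1\le z\le m$, and $w_z=0$ otherwise. Put $F=\phi(r_0)\sum_zw_zv_z$. Its translates are orthogonal, so $\tn F^2\le Cm$. The exchange of $v_0$ and $v_1$ changes the formal sum $\sum_xF_x$ by
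\[
H=(v_1-v_0)\sum_y(w_{-y}-w_{1-y})\phi(r_y).
\]
This function is odd under that exchange, and $\|H\|_2\le C$. The function $L_{\rm S}F$ agrees with $H$ up to translations of its terms, so it is good. The martingale in Dynkin's formula for $F$ has squared seminorm $\gamma t\|H\|_2^2$. Hence $L_{\rm H}F$ is good.

Since $L_{\rm H}v_z=\fp_{z-1}-\fp_z$, summation by parts gives
\[
\begin{aligned}
L_{\rm H}F={}&\fp_0\phi(r_0)+\phi'(r_0)v_1^2-\phi'(r_0)v_0v_1\\
&-\frac1m\sum_{z=1}^m\phi(r_0)\fp_z+\phi'(r_0)(v_1-v_0)\sum_{z\ge2}w_zv_z .
\end{aligned}
\]
The last three terms belong to the third, first and second class of Step 1, respectively. Moreover,
\[
\phi'(r_0)v_1^2=T\phi'(r_0)+(\E\phi')(v_1^2-T)+(\phi'(r_0)-\E\phi')(v_1^2-T),
\]
and the last term belongs to the third class. Finally, $\tn{v_1^2-v_0^2}=0$. Comparing with \eqref{eq:stress}, we conclude that $\fs_0$ is good.
\end{proof}

\end{document}
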